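\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Area}{\mathcal{A}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\cur}[1]{[\![#1]\!]}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Div}{div}

\newtheorem{oldthm}{Theorem}
\renewcommand{\theoldthm}{\Alph{oldthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Currents and Lebesgue area]{Currents and Lebesgue area: Federer's convergence theorem fails above dimension two}
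\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{28A75, 49Q15}
\keywords{Lebesgue area, integral current, Jordan hypersurface, finite perimeter, H\"older map, Sobolev map}

\begin{abstract}
Federer proved in 1961 that a continuous $k$-surface of finite Lebesgue area determines an integral current, provided that $k=2$ or the image has zero $(k+1)$-dimensional measure. We show the proviso cannot be removed for any $k\geq3$. There is a topologically flat $k$-sphere in $\RR^{k+1}$ which is a uniform limit of smooth spheres of bounded area whose enclosed volumes do not converge. Even sequences which realize the Lebesgue area can have different limit currents. The theorem holds in $W^{1,p}$ if and only if $p>k-1$, and its critical H\"older exponent is $(k-1)/k$.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Can one integrate differential forms over every continuous surface of finite area? Let $\Sph$ be the unit $k$-sphere. A Lipschitz map $g:\Sph\to\RR^N$ has an area $\Area(g)=\int_\Sph Jg$ and defines a current $[g]$, whose value on a smooth $k$-form $\omega$ is $\int_\Sph g^*\omega$. Given a continuous map $f:\Sph\to\RR^N$, call a sequence of smooth maps $g_j$ \emph{admissible} for $f$ if $g_j\to f$ uniformly and $\sup_j\Area(g_j)<\infty$. The \emph{Lebesgue area} of $f$ is
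\begin{equation}
L(f)=\inf\Big\{\liminf_{j\to\infty}\Area(g_j): (g_j)\text{ is admissible for }f\Big\}.
\end{equation}
We say $f$ has the \emph{convergence property} if the currents $[g_j]$ converge weakly for every admissible sequence. Since two sequences can be interlaced, the limit then depends only on $f$, and it serves as the integral over $f$. For $k=2$ a theory of such integrals was built by Cesari \cite{C}. Federer \cite{F61} treated all dimensions, under an extra hypothesis when $k>2$.

\begin{oldthm}[Federer 1961]\label{thmA}
Let $2\leq k\leq N$, and let $f:\Sph\to\RR^N$ be continuous with $L(f)<\infty$. If
\begin{equation}\label{hyp}
k=2\qquad\text{or}\qquad\Haus^{k+1}(f(\Sph))=0,
\end{equation}
then $f$ has the convergence property.
\end{oldthm}

Federer's full theorem allows other manifolds, and it localizes the limit current to a measure on the middle space of $f$. The second alternative in (\ref{hyp}) is a real restriction, for Besicovitch \cite{B} found embedded spheres with finite Lebesgue area and positive volume. Later work on higher dimensional area either assumes (\ref{hyp}) or replaces it by other conditions, such as Nishiura's cylindrical condition \cite{N61,G72a,G72b} or the Sobolev conditions of Goffman and Ziemer \cite{GZ,G73}. See \cite{N71} for the role of these added hypotheses. The methods of those papers give the following statement, for which we supply a short proof in \S\ref{sec5}.

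\begin{oldthm}[after Nishiura, Goffman and Ziemer, Gariepy]\label{thmB}
Let $2\leq k\leq N$, and let $f:\Sph\to\RR^N$ be continuous with $L(f)<\infty$. If $f\in W^{1,p}$ for some $p>k-1$, or $f\in C^{0,\alpha}$ for some $\alpha>(k-1)/k$, then $f$ has the convergence property.
\end{oldthm}

To our knowledge it has remained undecided whether finite area alone is enough when $k\geq3$, as it is when $k=2$. We show it is not, even for hypersurfaces with no topological pathology. An embedding of $\Sph$ in $\RR^{k+1}$ is \emph{flat} if it extends to a homeomorphism of $\RR^{k+1}$. Our main result is the following.

\begin{theorem}\label{main}
For every $k\geq3$ there are a flat embedding $f\in W^{1,k-1}(\Sph,\RR^{k+1})$ and an admissible sequence of smooth embeddings $g_j$ such that the volumes enclosed by $g_j(\Sph)$ do not converge. In particular, $f$ does not have the convergence property.
\end{theorem}

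The last assertion follows because the enclosed volume is $|[g_j](y_1\,dy_2\wedge\dots\wedge dy_{k+1})|$. Since $\RR^{k+1}\subset\RR^N$, the unrestricted form of Theorem \ref{thmA} is false whenever $3\leq k<N$. In all other cases (\ref{hyp}) holds automatically.

One might hope to recover a canonical current by using only those sequences which realize the Lebesgue area. This does not work either.

\begin{theorem}\label{minimal}
For every $k\geq3$ there are a flat embedding $f\in W^{1,k-1}(\Sph,\RR^{k+1})$ and two admissible sequences, both with areas tending to $L(f)$, whose currents converge to different limits.
\end{theorem}

Theorem \ref{main} shows the Sobolev exponent in Theorem \ref{thmB} is sharp. A different construction does the same for the H\"older exponent.

\begin{theorem}\label{holder}
Let $k\geq3$ and $0<\alpha<(k-1)/k$. There is a map $f\in C^{0,\alpha}(\Sph,\RR^{k+1})$ with $L(f)=0$ which has an admissible sequence whose currents converge to $\partial\cur{[0,1]^{k+1}}$.
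\end{theorem}

Our methods leave the endpoint undecided.

\begin{question}
Let $k\geq3$. Does every $C^{0,(k-1)/k}$ map of finite Lebesgue area have the convergence property?
\end{question}

Here is the idea behind Theorem \ref{main}. When $k\geq3$, the $1$-skeleton of a fine grid and its dual $(k-2)$-skeleton both have codimension at least two. Take a function which is $1$ near the first and $0$ near the second. If the transition occurs close to the $1$-skeleton, the graph is nearly the level $0$, in area as well as in measure. If it occurs close to the dual skeleton, the graph is nearly the level $1$. Yet the two graphs differ by a horizontal motion no larger than the grid. We iterate this in \S\ref{sec2}, which is elementary and independent of the rest of the paper.

In \S\ref{sec3} we find all limit currents of an embedded sphere (Proposition \ref{jordan}) and deduce Theorem \ref{minimal}. The tool is White's method \cite{W83,W84} for cancelling sheets by means of the Hurewicz theorem. Theorem \ref{holder} is proved in \S\ref{sec4} by wiring a $(k+1)$-dimensional grid into $\RR^k$. The count of wires is that of Kolmogorov and Barzdin \cite{KB}, and the extension to a map of zero area is in the spirit of Kaufman \cite{K}. That maps of manifolds of dimension at least three can raise dimension while keeping fibers connected is a classical phenomenon; see Walsh \cite{Wa}. Section \ref{sec5} records the sharp exponents and an application to the area formula.

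In \S\S\ref{sec2}--\ref{sec4} we fix $k\geq3$ and write $n=k+1$. The volume of $E\subset\RR^n$ is $|E|$ and its perimeter is $\Per(E)$; see \cite{M} for the standard facts about perimeter which we use. A Lipschitz map on $\Sph$ is a limit of smooth maps, uniformly and in $W^{1,k}$. Hence it is enough to construct admissible sequences of Lipschitz maps.

\section{Spheres with Two Enclosed Volumes}\label{sec2}

If $f:\Sph\to\RR^n$ is an embedding, we write $\Sigma=f(\Sph)$ and let $\Omega$ be the bounded component of $\RR^n\setminus\Sigma$. Thus $\overline\Omega=\Omega\cup\Sigma$. We shall prove a more precise form of Theorem \ref{main}.

\begin{theorem}\label{precise}
Let $G$ be an orientation preserving diffeomorphism of $\RR^n$, let $D_0=G(\overline B(0,1))$ and $D_1=G(\overline B(0,2))$, and let $\varepsilon>0$. There is a flat embedding $f\in W^{1,k-1}(\Sph,\RR^n)$ such that
\begin{enumerate}
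\item $D_0\subset\Omega\subset\overline\Omega\subset D_1$, $|\Omega\setminus D_0|<\varepsilon$ and $|D_1\setminus\overline\Omega|<\varepsilon$;
\item there are admissible sequences of smooth embeddings $(f^0_j)$ and $(f^1_j)$ with
\[
|\Area(f^i_j)-\Per(D_i)|<\varepsilon,\qquad [f_j^0]\to\partial\cur{\Omega},\qquad [f_j^1]\to\partial\cur{\overline\Omega};
\]
\item $\big|\int_\Sph Jf-\Per(D_0)\big|<\varepsilon$.
\end{enumerate}
\end{theorem}

If $2\varepsilon<|D_1\setminus D_0|$, then $|\overline\Omega|>|\Omega|$. Interlacing the sequences in (2) gives Theorem \ref{main}.

\subsection{Shortening the Tracks of a Collar}

\begin{lemma}\label{cylinder}
For every $\varepsilon>0$ there are a smooth isotopy $(\varphi_t)_{0\leq t\leq1}$ of $\Sph$ with $\varphi_0=\mathrm{id}$ and a smooth function $U:\Sph\times[0,1]\to(0,1)$ with $\partial_tU>0$ such that
\begin{gather}
|\varphi_t(x)-x|+|U(\varphi_t(x),t)-U(x,0)|<\varepsilon\quad\text{for all }x,t,\label{short}\\
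\|U(\cdot,0)\|_{W^{1,k-1}}+\|1-U(\cdot,1)\|_{W^{1,1}}<\varepsilon.\label{ends}
\end{gather}
\end{lemma}

\begin{proof}
Let $0<\eta<1/3$. Choose a smooth $\chi:\Sph\to[0,1]$ which vanishes near the north pole and satisfies $\|1-\chi\|_{W^{1,1}}<\eta$. Identify the complement of the pole with $\RR^k$ by stereographic projection, and suppose $\spt\chi\subset B(0,R)$. Choose $\delta>0$ so small that each cube of the grid $\delta\ZZ^k$ has diameter less than $\eta$ in both metrics, and $\chi$ oscillates by less than $\eta$ on it.

Let $\psi_s$ be the flow on $\RR^k$ of the vector field
\[
V(y)=-\big(\sin(2\pi y_1/\delta),\dots,\sin(2\pi y_k/\delta)\big).
\]
It acts on each coordinate separately and preserves each grid cube. Along an orbit $\dist(y_i,\delta\ZZ)$ is nonincreasing, and it tends to $0$ unless $y_i\in\delta(\ZZ+\frac12)$.

Let $\zeta:\RR^{k-1}\to[0,1]$ be a smooth nonincreasing function of the distance to $\delta\ZZ^{k-1}$, equal to $1$ near that lattice. Because $k-1\geq2$, points of $\RR^{k-1}$ have zero $(k-1)$-capacity. So we can make the $W^{1,k-1}$ norm of $\zeta$ on a period cell as small as we please. Write $\hat y^i$ for $y$ with its $i$th coordinate deleted, and put
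\[
u(y)=1-\prod_{i=1}^k\big(1-\zeta(\hat y^i)\big).
\]
We fix $\zeta$ so that $\|\chi u\|_{W^{1,k-1}(\Sph)}<\eta$. The function $u$ is nonincreasing in each $\dist(y_i,\delta\ZZ)$. Hence $u(\psi_s(y))$ is nondecreasing in $s$.

We claim that $u\circ\psi_T\to1$ in $W^{1,1}_{\mathrm{loc}}(\RR^k)$ as $T\to\infty$. On any line parallel to the $i$th axis, $u\circ\psi_T$ has variation at most $2$ per period. If no coordinate of $\hat y^i$ lies in $\delta(\ZZ+\frac12)$, then $u\circ\psi_T$ is identically $1$ on the line through $y$ for all large $T$. This covers almost every line, and the claim follows by dominated convergence. Fix $T$ with $\|1-\chi\cdot(u\circ\psi_T)\|_{W^{1,1}(\Sph)}<2\eta$, and define
\[
U(y,t)=\eta+\eta t+(1-3\eta)\,\chi(y)\,u(\psi_{Tt}(y)).
\]
Then $\eta\leq U\leq1-\eta$ and $\partial_tU\geq\eta$. The left side of (\ref{ends}) is at most $C(k)\eta$.

Let $\chi'$ be a compactly supported cutoff function equal to $1$ on $B(0,R+1)$, and let $\varphi_t$ be the flow of $-T\chi'V$. It also preserves each grid cube, so $|\varphi_t(x)-x|<\eta$. Whenever $\varphi_t(x)\in\spt\chi$, the orbit of $x$ lies in $B(0,R+1)$ and $\psi_{Tt}(\varphi_t(x))=x$. Therefore, for every $x\in\RR^k$,
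\[
U(\varphi_t(x),t)-U(x,0)=\eta t+(1-3\eta)\,u(x)\big(\chi(\varphi_t(x))-\chi(x)\big).
\]
This has modulus at most $2\eta$, and the lemma follows on taking $\eta$ small.
\end{proof}

A \emph{collar} is a smooth embedding $\Phi:\Sph\times[0,1]\to\RR^n$. Its \emph{ends} are the maps $\Phi^i=\Phi(\cdot,i)$, $i=0,1$, and its \emph{track} over $x$ is the arc $\Phi(\{x\}\times[0,1])$.

\begin{lemma}\label{collar}
For every collar $\Phi$ and $\varepsilon>0$ there is a collar $\Psi$ with image in $\Phi(\Sph\times(0,1))$ which has the following properties.
\begin{enumerate}
\item The track of $\Psi$ over $x$ has diameter less than $\varepsilon$, and lies in the $\varepsilon$-neighborhood of the track of $\Phi$ over $x$.
\item The quantities $\|\Psi^0-\Phi^0\|_{W^{1,k-1}}$, $\|J\Psi^0-J\Phi^0\|_{L^1}$ and $|\Area(\Psi^1)-\Area(\Phi^1)|$ are less than $\varepsilon$.
\item The closure of $\operatorname{im}\Phi\setminus\operatorname{im}\Psi$ consists of two disjoint shells of total volume less than $\varepsilon$. They are the images of collars $\Lambda_0,\Lambda_1$, where $\Lambda_i$ has ends $\Phi^i$ and $\Psi^i$, and its track over $x$ lies in the $\varepsilon$-neighborhood of the track of $\Phi$ over $x$.
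\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{cylinder} with a small parameter $\varepsilon'$ and set
\begin{align*}
\Psi(x,t)&=\Phi\big(\varphi_t(x),U(\varphi_t(x),t)\big),\\
\Lambda_0(x,t)&=\Phi\big(x,tU(x,0)\big),\\
\Lambda_1(x,t)&=\Phi\big(\varphi_t(x),1-t+tU(\varphi_t(x),1)\big).
\end{align*}
These are embeddings, since $\partial_tU>0$ and $0<U<1$. The assertions about tracks follow from (\ref{short}), and the volume bound follows from (\ref{ends}).

For a smooth $v:\Sph\to[0,1]$ put $\Phi_v(y)=\Phi(y,v(y))$. Then $D\Phi_v=D_y\Phi+\partial_t\Phi\otimes\nabla v$. The second term has rank at most one, so the $k\times k$ minors of $D\Phi_v$ are affine in $\nabla v$. Thus, with $C$ depending only on $\Phi$,
\[
|\Phi_v-\Phi^i|+|D\Phi_v-D\Phi^i|+|J\Phi_v-J\Phi^i|\leq C\big(|v-i|+|\nabla v|\big)\qquad(i=0,1).
\]
Now $\Psi^0=\Phi_{U(\cdot,0)}$ and $\Psi^1=\Phi_{U(\cdot,1)}\circ\varphi_1$. Area is unchanged by reparametrization, so (2) follows from (\ref{ends}) when $\varepsilon'$ is small.
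\end{proof}

\subsection{Passing to the Limit}

\begin{proof}[Proof of Theorem \ref{precise}]
Start with $\Phi_0(x,t)=G((1+t)x)$. Obtain $\Phi_j$ from $\Phi_{j-1}$ by Lemma \ref{collar} with parameter $\varepsilon_j$. Let $\mu_j>0$ be the least distance between two tracks of $\Phi_j$ over points at distance at least $1/(j+1)$. We choose the parameters inductively so that
\[
\sum_{i\geq1}\varepsilon_i<\varepsilon\qquad\text{and}\qquad\sum_{i>j}\varepsilon_i<\mu_j/3\quad\text{for all }j.
\]
By part (1) of the lemma, $\Phi_j(x,t)$ converges uniformly to a continuous map $f(x)$ independent of $t$. The point $f(x)$ lies within $\mu_j/3$ of the track of $\Phi_j$ over $x$, for every $j$. Hence $f$ is injective. Moreover $\Sigma=\bigcap_j\operatorname{im}\Phi_j$, and this set meets none of the shells.

To see that $f$ is flat, define $\Theta:\Sph\times[1,2]\to\RR^n$ as follows. Run through the successive shells $\Lambda_0$ on a sequence of intervals increasing from $1$ to $3/2$. Run through the shells $\Lambda_1$ on a sequence of intervals decreasing from $2$ to $3/2$. Finally put $\Theta(x,3/2)=f(x)$. By part (3) of the lemma, $\Theta$ is a continuous bijection onto $\operatorname{im}\Phi_0$. The map equal to $\Theta(x,r)$ at $rx$ for $1\leq r\leq2$, and to $G$ elsewhere, is a homeomorphism of $\RR^n$. After a dilation of the domain it extends $f$.

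It follows that $\Omega\setminus D_0$ and $D_1\setminus\overline\Omega$ are covered by the shells, which gives (1). Put $f_j^i=\Phi_j^i$. The regions enclosed by $f_j^0$ increase to $\Omega$, and those enclosed by $f_j^1$ decrease to $\overline\Omega$. All these embeddings are isotopic to $G|_\Sph$, so they carry the outward orientation. Together with part (2) of the lemma, this gives (2).

Finally, $(f_j^0)$ is Cauchy in $W^{1,k-1}$ and $(Jf_j^0)$ is Cauchy in $L^1$. Hence $f\in W^{1,k-1}$. Along a subsequence $Df_j^0\to Df$ almost everywhere, so the $L^1$ limit of $Jf_j^0$ is $Jf$. This gives (3).
\end{proof}

\section{Prescribing the Limit Current}\label{sec3}

\subsection{Creating and Cancelling Sheets}

The lemmas of this subsection are a version of White's argument \cite{W83,W84}. Constants $C$ here depend only on $k$.

Take the cubical grid of side $h$ in $\RR^n$, and cut it by finitely many additional hyperplanes. We call the resulting complex of convex cells a \emph{subdivision of mesh $h$}. Its $k$-cells are \emph{faces}, and $X$ denotes their union. A \emph{box} is a rectangular box made of grid cubes.

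\begin{definition}
A continuous map $g:\Sph\to X$ is \emph{regular} if only finitely many points are sent to barycenters of faces, and near each of these \emph{marked points} $g$ is a diffeomorphism into the face. A marked point $x$ \emph{carries} the face $\sigma_x$ containing $g(x)$, oriented by $g$. We put $c(g)=\sum_x\sigma_x$.
\end{definition}

Every continuous map $\Sph\to\RR^n$ is within $Ch$ of a regular map, by radial projection in the $n$-cells followed by smoothing and transversality in the open faces. The chain $c(g)$ represents the image of the fundamental class in $H_k(X)$. Therefore $c(g)=\partial\cur{w_g}$, where $w_g(y)$ is the winding number of $g$ about $y$.

\begin{lemma}\label{lip}
Within $Ch$ of any regular map $g$ there is a Lipschitz map $\tilde g$ with $[\tilde g]=c(g)$ and $\Area(\tilde g)=\sum_x\Haus^k(\sigma_x)$.
\end{lemma}

\begin{proof}
Shrink each face about its barycenter by a small common factor. The preimage of the shrunken faces then consists of disjoint closed neighborhoods of the marked points, each mapped diffeomorphically. Compose $g$ with the map of $X$ which dilates each shrunken face to full size and projects the remainder radially to the boundary of the face. The complement of our neighborhoods now maps into the $(k-1)$-skeleton. A finite polyhedron is a Lipschitz neighborhood retract, so we can approximate this part by a Lipschitz map into the skeleton with the same boundary values. It contributes nothing to the area or the current.
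\end{proof}

\begin{lemma}\label{hurewicz}
Let $g$ be regular, let $V\subset\Sph$ be a smooth closed $k$-ball with no marked point on its boundary, and suppose $g(V)$ lies in a box $B$. Let $\sigma_1,\dots,\sigma_l$ ($l\geq0$) be oriented faces in $B$ with $\partial\sum_i\sigma_i=\partial\sum_{x\in V}\sigma_x$. Then $g$ can be changed inside $V$ to a regular map which sends $V$ into $B$ and whose marked points in $V$ carry exactly $\sigma_1,\dots,\sigma_l$.
\end{lemma}

\begin{proof}
Let $Y$ be $X\cap B$ with the barycenters of the faces removed. It deformation retracts to the $(k-1)$-skeleton of $B$, which is $(k-2)$-connected. Since $k\geq3$, the space $Y$ is simply connected and the Hurewicz map $\pi_{k-1}(Y)\to H_{k-1}(Y)$ is an isomorphism. Deleting small balls around the marked points shows that $g|_{\partial V}$ represents $\partial\sum_{x\in V}\sigma_x$.

Choose disjoint small balls $V_1,\dots,V_l$ inside $V$. Map $V_i$ by an orientation preserving diffeomorphism onto a small ball about the barycenter of $\sigma_i$. The obstruction to extending over the rest of $V$ with values in $Y$ is the class of $g|_{\partial V}$ minus the sum of the classes of the spheres $\partial V_i$. It vanishes by hypothesis.
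\end{proof}

We use Lemma \ref{hurewicz} through two operations on a regular map $g$.

\smallskip\noindent\emph{Creation.} Let $x$ be an unmarked point and let $P$ be an oriented $n$-cell. In an arbitrarily small ball about $x$ we can introduce marked points carrying the faces of $\partial P$. This moves $g$ by at most $C(h+\dist(g(x),P))$.

\smallskip\noindent\emph{Cancellation.} Suppose we are given disjoint pairs of marked points, such that the two points of a pair carry the same face with opposite orientations. Suppose each pair lies in a connected open set $O$ with $\diam g(O)\leq\lambda$. Then all the pairs can be removed, moving $g$ by at most $C(h+\lambda)$. Indeed, join each pair by a smooth arc in its set $O$. As $k\geq3$, general position makes the arcs embedded, disjoint, and free of other marked points. Thicken them to disjoint balls and apply the lemma with $l=0$.

\subsection{The Limit Currents of an Embedded Sphere}

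Let $f:\Sph\to\RR^n$ be an embedding, oriented so that its winding number in $\Omega$ is $1$. Let $\mathcal W$ be the set of integer valued $w\in BV(\RR^n)$ which equal $1_\Omega$ almost everywhere off $\Sigma$. Write $\|Dw\|$ for the total variation.

\begin{proposition}\label{jordan}
The limits of the currents of admissible sequences for $f$ are exactly the currents $\partial\cur w$ with $w\in\mathcal W$. Each is attained by a sequence whose areas tend to $\|Dw\|$. Consequently
\begin{equation}\label{obstacle}
L(f)=\min\{\Per(E):\Omega\subset E\subset\overline\Omega\}.
\end{equation}
\end{proposition}

\begin{proof}
Let $(g_j)$ be admissible. Then $[g_j]=\partial\cur{w_{g_j}}$ and $\|Dw_{g_j}\|\leq\Area(g_j)$. The functions $w_{g_j}$ vanish outside a fixed ball, and on each compact subset of $\RR^n\setminus\Sigma$ they eventually equal $1_\Omega$. By compactness in $BV$, a subsequence converges in $L^1$ to some $w\in\mathcal W$ with $\|Dw\|\leq\liminf\Area(g_j)$.

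Conversely, let $w\in\mathcal W$ and $\varepsilon>0$. Truncate $w$, and approximate its finitely many level sets by polyhedral sets after mollifying at a scale smaller than $\varepsilon$. We obtain an integer valued function $w'$, constant on the cells of a subdivision of mesh $\varepsilon$, such that
\[
\|w'-w\|_{L^1}<\varepsilon,\qquad\|Dw'\|<\|Dw\|+\varepsilon,\qquad w'(y)=1_\Omega(y)\text{ if }\dist(y,\Sigma)>\varepsilon.
\]
Take a regular map $g$ within $C\varepsilon$ of $f$. The chain $w'-w_g$ is a finite sum of oriented $n$-cells, each within $C\varepsilon$ of $\Sigma$. Perform one creation for each term, in disjoint balls whose images are within $C\varepsilon$ of the corresponding cells. The new map $g'$ is within $C\varepsilon$ of $f$, and $c(g')=\partial\cur{w'}$.

Over each face, form as many pairs of oppositely oriented marked points as possible. The points $x,x'$ of a pair satisfy $|f(x)-f(x')|\leq C\varepsilon$. Both $f$ and $f^{-1}$ are uniformly continuous. Hence $x$ and $x'$ lie in a spherical cap whose image under $g'$ has diameter at most $\lambda(\varepsilon)$, where $\lambda(\varepsilon)\to0$ as $\varepsilon\to0$. Cancel all the pairs and apply Lemma \ref{lip}. We get a Lipschitz map within $C(\varepsilon+\lambda(\varepsilon))$ of $f$, with current $\partial\cur{w'}$ and area $\|Dw'\|$. Now let $\varepsilon\to0$.

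Thus $L(f)=\min_{\mathcal W}\|Dw\|$. By the coarea formula $\Per(\{w\geq1\})\leq\|Dw\|$, which gives (\ref{obstacle}).
\end{proof}

For embedded hypersurfaces this identifies the exact substitute for (\ref{hyp}).

\begin{corollary}
An embedding $f:\Sph\to\RR^{k+1}$ with $L(f)<\infty$ has the convergence property if and only if $f(\Sph)$ contains no set of finite perimeter and positive volume.
\end{corollary}

\begin{proof}
If $Z$ is such a set and $w\in\mathcal W$, then $w+1_Z\in\mathcal W$. If $w,w'\in\mathcal W$ are distinct, then $\Sigma\cap\{w\neq w'\}$ is such a set.
\end{proof}

\subsection{Two Minimizers}

We now arrange for (\ref{obstacle}) to have two solutions. Let $B$ be the open unit ball of $\RR^n$. Fix a finite union $F\subset B$ of disjoint closed balls $\overline B(y_i,r_i)$ with $\Per(F)>\Per(B)+1$.

\begin{lemma}\label{barrier}
There are $c_0,v>0$ such that every bounded set $E\supset F$ with $|E\setminus F|\leq v$ satisfies $\Per(E)\geq\Per(F)+c_0|E\setminus F|$.
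\end{lemma}

\begin{proof}
Choose $s>0$ so that the balls $\overline B(y_i,r_i+2s)$ are disjoint, and let $O=\{\dist(\cdot,F)>s\}$. For $r_i\leq|y-y_i|\leq r_i+s$ put
\[
\xi(y)=r_i^{k-1}|y-y_i|^{-k}(y-y_i).
\]
There $\Div\xi=r_i^{k-1}|y-y_i|^{-k}\geq c_0>0$, and $\xi$ is the outer unit normal on $\partial F$. Extend $\xi$ to a compactly supported Lipschitz field with $|\xi|\leq1$ everywhere and $|\xi|\leq1-c$ on $O$, for some $c>0$. The Gauss--Green theorem gives
\begin{align*}
\Per(E)&\geq\int_E\Div\xi+c\Per(E;O)\\
&\geq\Per(F)+c_0|E\setminus F|-C|E\cap O|+c\Per(E;O).
\end{align*}
By the relative isoperimetric inequality in $O$, we have $\Per(E;O)\geq c'|E\cap O|^{k/n}$. So the last term outweighs the one before it when $v$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{minimal}]
Join the balls of $F$ by thin tubes along a tree of arcs. This gives a smoothly embedded closed $n$-ball $D_0$ with
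\[
F\subset D_0\subset B,\qquad|D_0\setminus F|<v/2,\qquad\Per(D_0)<\Per(F)+c_0v/2.
\]
Any two smooth closed $n$-balls in $B$ are related by a compactly supported diffeomorphism of $B$ \cite{P}. So there is $G$ as in Theorem \ref{precise} with this $D_0$ and with $D_1=\overline B$. Conjugating radial maps by $G$, we find a compactly supported smooth isotopy $(H_t)_{0\leq t\leq1}$ of $\RR^n$ such that $H_0=\mathrm{id}$, each $H_t$ is the identity on a fixed open set $N\supset D_0$, and $|H_1(\overline B)\setminus F|<v$.

Apply Theorem \ref{precise} with a small $\varepsilon<1$. By lower semicontinuity,
\[
\Per(\Omega)\leq\Per(D_0)+\varepsilon,\qquad\Per(\overline\Omega)\leq\Per(B)+\varepsilon<\Per(F).
\]
As $\varepsilon\to0$ the sets $\Omega$ converge to $D_0$ in measure, so $\liminf\Per(\Omega;N)\geq\Per(D_0)$. Hence $\Per(\Omega;\RR^n\setminus N)\to0$. We may therefore fix $\varepsilon$ so that
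\begin{equation}\label{below}
\Per(H_t(\Omega))<\Per(F)+c_0v\quad\text{for all }t\in[0,1].
\end{equation}

Call $E$ \emph{$t$-minimal} if it minimizes $\Per(H_t(E))$ subject to $\Omega\subset E\subset\overline\Omega$. Such sets exist for every $t$. By (\ref{below}) and Lemma \ref{barrier}, no $t$-minimal set has $|H_t(E)\setminus F|=v$. Let $I_-$ be the set of $t$ for which some $t$-minimal set has $|H_t(E)\setminus F|\leq v$. Define $I_+$ in the same way with $\geq v$.

Both sets are closed. Indeed, $\Per(H_s(E))/\Per(H_t(E))\to1$ uniformly in $E$ as $s\to t$, so $s$-minimal sets subconverge in measure to a $t$-minimal set. Clearly $1\in I_-$. A $0$-minimal set has perimeter at most $\Per(\overline\Omega)<\Per(F)$, so Lemma \ref{barrier} shows $0\in I_+$. Since $I_-\cup I_+=[0,1]$ is connected, some $t$ belongs to both.

For this $t$, the problem (\ref{obstacle}) for the flat embedding $H_t\circ f\in W^{1,k-1}$ has two minimizers of different volume. Apply Proposition \ref{jordan} to each of them.
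\end{proof}

\section{H\"older Maps of Zero Area}\label{sec4}

Fix an integer $m\geq2$. Let $\mathcal Q_j$ be the family of closed cubes of side $m^{-j}$ which tile $Q_0=[0,1]^n$, and write $\hat Q$ for the parent of $Q$. Two cubes of $\mathcal Q_j$ are \emph{adjacent} if they share a $k$-dimensional face. No three cubes are pairwise adjacent. We reduce Theorem \ref{holder} to the following statement.

\begin{proposition}\label{wiring}
There is $c_1=c_1(k)\in(0,1/3)$ with the following property. Put $\rho=c_1m^{-k/(k-1)}$. There are $c=c(k,m)>0$ and nonempty compact connected sets $K_Q\subset\RR^k$, $Q\in\bigcup_j\mathcal Q_j$, such that $K_Q\subset K_{\hat Q}$ and, for distinct $Q,Q'\in\mathcal Q_j$,
\begin{enumerate}
\item $K_Q\cap K_{Q'}\neq\emptyset$ if $Q$ and $Q'$ are adjacent;
\item $\dist(K_Q,K_{Q'})\geq10c\rho^j$ otherwise.
\end{enumerate}
\end{proposition}

\subsection{Constructing the Map}

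\begin{proof}[Proof of Theorem \ref{holder}]
Choose $m$ so large that $\alpha<\log m/\log(1/\rho)$. This is possible since the right side tends to $(k-1)/k$. Let $\delta_j=c\rho^j$, and let $d_j$ be the distance to $\bigcup_{Q\in\mathcal Q_j}K_Q$. For $Q\in\mathcal Q_j$ let $y_Q$ be the center of $Q$ and $\theta_Q=(4\delta_j-\dist(\cdot,K_Q))_+$. On $\{d_j\leq3\delta_j\}$ we have $\sum_Q\theta_Q\geq\delta_j$, and we define
\[
\pi_j=\frac{\sum_Q\theta_Q\,y_Q}{\sum_Q\theta_Q},\qquad\hat\pi_j=\frac{\sum_Q\theta_Q\,y_{\hat Q}}{\sum_Q\theta_Q}\quad(j\geq1),
\]
with sums over $\mathcal Q_j$. By (2), at any point at most two of the $\theta_Q$ are positive, and if there are two, the cubes are adjacent. Moreover $\theta_Q>0$ implies $\theta_{\hat Q}>0$.

Let $f_0\equiv y_{Q_0}$. For $j\geq1$, with $s$ ranging over $[0,1]$, put
\[
f_j=\begin{cases}
f_{j-1}&\text{where }d_j\geq3\delta_j,\\
(1-s)\hat\pi_j+s\pi_{j-1}&\text{where }d_j=(2+s)\delta_j,\\
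(1-s)\pi_j+s\hat\pi_j&\text{where }d_j=(1+s)\delta_j,\\
\pi_j&\text{where }d_j\leq\delta_j.
\end{cases}
\]
The pieces agree, because $\{d_j\leq3\delta_j\}\subset\{d_{j-1}\leq\delta_{j-1}\}$ and $f_{j-1}=\pi_{j-1}$ there. All the $f_j$ are constant outside a fixed ball, so we regard them as maps on $\Sph$.

In the second case, $\hat\pi_j$ and $\pi_{j-1}$ lie on a common segment joining the centers of equal or adjacent cubes of $\mathcal Q_{j-1}$. In the third case, the value has the form
\[
(1-s)\big(\lambda y_Q+(1-\lambda)y_{Q'}\big)+s\big(\lambda y_{\hat Q}+(1-\lambda)y_{\hat Q'}\big),\qquad0\leq\lambda\leq1.
\]
So the image of $f_j$ lies in finitely many Lipschitz images of a square. Since $k\geq3$, it is $\Haus^k$-null and $\Area(f_j)=0$.

The centers which enter at a given point of $\{d_j\leq3\delta_j\}$ lie within $Cm^{-j}$ of one another, where $C=C(k,m)$. Hence $|f_j-f_{j-1}|\leq Cm^{-j}$, and $f_j$ has Lipschitz constant at most $C(m\rho)^{-j}$. The uniform limit $f$ therefore satisfies
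\[
|f(x)-f(x')|\leq Cm^{-j}+C(m\rho)^{-j}|x-x'|\quad\text{for all }j.
\]
Taking $\rho^j$ comparable to $|x-x'|$ shows $f\in C^{0,\alpha}$. Also $L(f)=0$.

It remains to build the second sequence. Use the cubical grid of side $h=m^{-j}$. In each cube, project the image of $f_j$ radially to the boundary from an interior point which it misses. The result is still compact and $\Haus^k$-null, so we can repeat this in each face. We obtain a regular map with no marked points, within $Ch$ of $f_j$.

For $Q\in\mathcal Q_j$ let $O_Q$ be the open $\delta_j$-neighborhood of $K_Q$. It is connected, and $|f_j-y_Q|\leq h$ on it. In disjoint small balls, one in each $O_Q$, create marked points carrying the faces of $\partial Q$. The common face of adjacent cubes $Q,Q'$ is then carried twice, with opposite orientations. The two marked points lie in $O_Q\cup O_{Q'}$. This set is connected by (1), and its image has diameter at most $Ch$. Cancel all such pairs. Only the faces on $\partial Q_0$ remain. By Lemma \ref{lip} there is a Lipschitz map $g_j$ with
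\[
|g_j-f_j|\leq Cm^{-j},\qquad[g_j]=\partial\cur{Q_0},\qquad\Area(g_j)=2n.\qedhere
\]
\end{proof}

\subsection{Wiring One Generation}

Write points of $\RR^k$ as $(z,t)\in\RR^{k-1}\times\RR$, and think of $t$ as time. Index the children of a cube by $a\in\{0,\dots,m-1\}^n$ and put $|a|=\sum_ia_i$. A \emph{row} $r=(i,b)$, where $1\leq i\leq n$ and $b\in\{0,\dots,m-1\}^k$, is the set of $a$ which become $b$ when $a_i$ is deleted. We call $i$ its \emph{direction}. Put
\[
\tau=\frac1{2nm},\qquad J_a=\big[(2|a|+1)\tau,\,(2|a|+2)\tau\big]\subset[\tau,1-\tau].
\]
Along a row the intervals $J_a$ are disjoint and occur in order.

Fix distinct points $p_0,\dots,p_{2n}\in B(0,1/4)\subset\RR^{k-1}$, and $0<\kappa<1/100$ such that their mutual distances are at least $10\kappa$. If $c_1=c_1(k)$ is small enough, we can choose $m^k$ points $q_b\in B(0,\kappa/2)\subset\RR^{k-1}$ with mutual distances at least $10\rho$. This step determines the exponent. We also take $c_1\leq\min(\kappa/10,1/(4n))$, so that $\rho\leq\kappa/10$ and $\rho\leq\tau/2$. Put $z_a=p_0+q_{(a_1,\dots,a_k)}$. If $a\neq a'$ and $|a|=|a'|$, then $|z_a-z_{a'}|\geq10\rho$.

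\begin{lemma}\label{gadget}
There are Lipschitz paths $\gamma_r:[0,1]\to B(0,1/2)\subset\RR^{k-1}$, one for each row $r=(i,b)$, such that
\begin{enumerate}
\item $\gamma_r(0)=\gamma_r(1)=p_i+q_b$;
\item $|\gamma_r(t)-\gamma_{r'}(t)|\geq3\kappa\rho$ for $r\neq r'$ and all $t$;
\item for $t\in J_a$, we have $\gamma_r(t)=z_a+\rho p_i$ if $a\in r$, and $|\gamma_r(t)-z_a|\geq3\rho$ if $a\notin r$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the interval $[(2l+1)\tau,(2l+2)\tau]$, where $0\leq l\leq n(m-1)$, let $\gamma_r=z_a+\rho p_i$ if $r$ contains an element $a$ with $|a|=l$. Otherwise let $\gamma_r=p_i+q_b$. Together with (1) this prescribes finitely many configurations of points, and (3) holds.

Give row $(i,b)$ the temporary position $p_{n+i}+q_b$. In the union of any one prescribed configuration with the temporary one, all mutual distances are at least $10\kappa\rho$. During each remaining time interval, move the points one at a time to their temporary positions, and then one at a time to their next positions. The moving point must avoid the closed balls of radius $3\kappa\rho$ about the stationary points. These balls are disjoint and lie inside $B(0,1/2)$. Because $k-1\geq2$, their complement in $B(0,1/2)$ is connected, so a polygonal path is available.
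\end{proof}

\subsection{Proof of Proposition \ref{wiring}}

A \emph{row of generation $j$} is a line of $m^j$ cubes of $\mathcal Q_j$ parallel to a coordinate axis. To each $Q\in\mathcal Q_j$ we assign a point $z_Q$ and an interval $J_Q=[t_Q,t_Q+\tau^j]$. To each row $R$ we assign a path $\gamma_R:[0,1]\to\RR^{k-1}$.

In generation $0$ let $z_{Q_0}=0$, $J_{Q_0}=[0,1]$, and $\gamma_R\equiv p_i$ for the row of direction $i$. The child $a$ of $Q\in\mathcal Q_j$ receives the point $z_Q+\rho^jz_a$ and the interval $t_Q+\tau^jJ_a$. Two intervals of generation $j$ either coincide or are at least $\tau^j$ apart, and along a row they are disjoint and occur in order. A row of generation $j+1$ is specified by a row $R$ of generation $j$ and a row $r$ of the same direction $i$. Put
\begin{equation}\label{paths}
\gamma_{(R,r)}(t)=\gamma_R(t)+\rho^j\big(\gamma_r(s)-p_i\big),
\end{equation}
where $s=(t-t_Q)/\tau^j$ if $t\in J_Q$ for some $Q\in R$, and $s=0$ otherwise. In the latter case we say $R$ is \emph{free} at time $t$. The paths are continuous by Lemma \ref{gadget}(1). Since $\rho/\tau\leq1/2$, they all have Lipschitz constant at most $\Lambda=2\max_r\operatorname{Lip}\gamma_r$.

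By induction, $\gamma_R=z_Q+\rho^jp_i$ on $J_Q$ whenever $Q\in R$ and $R$ has direction $i$. Hence $\gamma_{(R,r)}(t)=z_Q+\rho^j\gamma_r(s)$ on $J_Q$. We claim that in generation $j$,
\begin{align}
|\gamma_R(t)-\gamma_{R'}(t)|&\geq3\kappa\rho^j&&\text{if }R\neq R',\label{h1}\\
|\gamma_R(t)-z_Q|&\geq3\rho^j&&\text{if }Q\notin R\text{ and }t\in J_Q,\label{h2}\\
|z_Q-z_{Q'}|&\geq3\rho^j&&\text{if }Q\neq Q'\text{ and }J_Q=J_{Q'}.\label{h3}
\end{align}
This is clear for $j=0$. Assume it for $j$ and fix $t$. The points of generation $j+1$ which occur in these inequalities at time $t$ fall into clusters. There is one in $\overline B(z_Q,\rho^j/2)$ for each $Q\in\mathcal Q_j$ with $t\in J_Q$, and one in $\overline B(\gamma_R(t),\kappa\rho^j/2)$ for each free row $R$ of generation $j$. By the inductive hypothesis, distinct clusters are at least $2\kappa\rho^j\geq3\rho^{j+1}$ apart. Within a cluster the inequalities are those of Lemma \ref{gadget}, together with $|z_a-z_{a'}|\geq10\rho$, scaled by $\rho^j$. This proves the claim.

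Define cylinders and tubes in $\RR^k$ by
\[
B_Q=\overline B(z_Q,\rho^j)\times J_Q,\qquad T_R=\{(z,t):0\leq t\leq1,\ |z-\gamma_R(t)|\leq\kappa\rho^j\}.
\]
If $(z,t)\in T_R$ and $(z',t')\in T_{R'}$ with $R\neq R'$, then (\ref{h1}) gives $\kappa\rho^j\leq|z-z'|+\Lambda|t-t'|$. Arguing likewise with (\ref{h2}) and (\ref{h3}), and using $\tau^j\geq\rho^j$, we find that in generation $j$
\begin{equation}\label{sep}
\dist(T_R,T_{R'}),\ \dist(B_Q,T_R),\ \dist(B_Q,B_{Q'})\ \geq\ \frac{\kappa\rho^j}{1+\Lambda}
\end{equation}
whenever $R\neq R'$, $Q\notin R$, and $Q\neq Q'$, respectively.

Next we share each tube among the cubes of its row. Put $I_{Q_0,i}=[0,1]$. Given $I_{Q,i}\supset J_Q$ and a row of children of $Q$ of direction $i$, cut $I_{Q,i}$ at the midpoints of the $m-1$ gaps between the intervals $J$ of these children. Assign the $m$ closed pieces to the children in order. Then $J_Q\subset I_{Q,i}$ in every generation, and along any row of direction $i$ the intervals $I_{Q,i}$ tile $[0,1]$ in order. With $R_i$ the row of direction $i$ through $Q$, define
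\[
K_Q=B_Q\cup\bigcup_{i=1}^n\{(z,t)\in T_{R_i}:t\in I_{Q,i}\}.
\]
Each piece of tube passes through $B_Q$, so $K_Q$ is compact and connected. Adjacent cubes share a cross section of a tube, which gives (1).

The cylinder of a child of $Q$ lies in $B_Q$. Its pieces of tube lie in $B_Q$ at times in $J_Q$. At the other times in $I_{Q,i}$ the row $R_i$ is free, and (\ref{paths}) shows they lie in $T_{R_i}$, since $\kappa/2+\kappa\rho\leq\kappa$. Thus the sets $K_Q$ are nested.

Finally let $Q,Q'\in\mathcal Q_j$ be distinct and not adjacent. A piece of $K_Q$ and a piece of $K_{Q'}$ are separated by (\ref{sep}), unless $Q$ and $Q'$ lie in a common row, say of direction $i$, and each piece is either the cylinder or the piece of that row's tube. In that case a third cube lies between $Q$ and $Q'$, so $I_{Q,i}$ and $I_{Q',i}$ are at least $\tau^j\geq\rho^j$ apart. Therefore (2) holds with $10c=\kappa/(1+\Lambda)$.\qed

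\section{Sharp Exponents and the Area Formula}\label{sec5}

For completeness we prove Theorem \ref{thmB}. The argument is the classical one: cut the surface along sets with negligible projections, and compare degrees.

\begin{proof}[Proof of Theorem \ref{thmB}]
Almost every section $\Gamma$ of $\Sph$ by a hyperplane parallel to a coordinate hyperplane satisfies $\Haus^k(f(\Gamma))=0$. In the H\"older case, $\dim f(\Gamma)\leq(k-1)/\alpha<k$. In the Sobolev case, $f|_\Gamma\in W^{1,p}$ for almost every $\Gamma$, and Morrey's inequality gives $\Haus^{k-1}(f(\Gamma))<\infty$. So finitely many such sections cut $\Sph$ into arbitrarily small open pieces $O$ with $\Haus^k(f(\partial O))=0$.

By the compactness theorem for integral currents \cite{FF}, every admissible sequence has a subsequence whose currents converge to an integral current. Let $T,T'$ be two such limits, along sequences with areas at most $M$. It suffices to show $T=T'$. Let $P:\RR^N\to\RR^k$ be a coordinate projection, let $\omega=P^*(dy_1\wedge\dots\wedge dy_k)$, and let $a$ be a continuous function on $\RR^N$. Define a signed measure on $\RR^k$ by
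\[
\nu(b)=(T-T')\big(a\,(b\circ P)\,\omega\big).
\]
Since $T$ and $T'$ are rectifiable, the area formula shows $\nu$ is absolutely continuous with respect to Lebesgue measure.

Given $\varepsilon>0$, choose the pieces $O$ so that $|a\circ f-a_O|<\varepsilon$ on $O$, for constants $a_O$. The set $Z=\bigcup_OP(f(\partial O))$ is compact and null. Let $b\in C_c(\RR^k\setminus Z)$ with $|b|\leq1$. For any admissible sequence and all large $j$, homotopy invariance of the degree gives
\[
\int_Og_j^*\big((b\circ P)\,\omega\big)=\int_{\RR^k}b(y)\deg(P\circ f,O,y)\,dy.
\]
Hence the values of $T$ and $T'$ on $a\,(b\circ P)\,\omega$ are both within $M\varepsilon$ of
\[
\sum_Oa_O\int_{\RR^k}b(y)\deg(P\circ f,O,y)\,dy.
\]
It follows that $|\nu|(\RR^k)=|\nu|(\RR^k\setminus Z)\leq2M\varepsilon$. So $\nu=0$ and $T(a\omega)=T'(a\omega)$. Since $a$ and $P$ were arbitrary, $T=T'$.
\end{proof}

Combining Theorem \ref{thmB} with Theorems \ref{main} and \ref{holder}, we obtain both thresholds.

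\begin{corollary}
Let $3\leq k<N$, and consider continuous maps $\Sph\to\RR^N$ of finite Lebesgue area. All such maps of class $W^{1,p}$ have the convergence property if and only if $p>k-1$. All such maps of class $C^{0,\alpha}$ have it if $\alpha>(k-1)/k$, but not if $\alpha<(k-1)/k$.
\end{corollary}

Goffman and Ziemer \cite{GZ} identified the Lebesgue area with the classical area integral for a class of Sobolev maps with exponents greater than $k-1$. At the exponent $k-1$, the integral is not even a lower bound for the Lebesgue area of an embedding.

\begin{corollary}
For every $k\geq3$ and $\varepsilon>0$ there is a flat embedding $f\in W^{1,k-1}(\Sph,\RR^{k+1})$ with
\[
L(f)<\varepsilon\qquad\text{and}\qquad\frac1\varepsilon<\int_\Sph Jf<\infty.
\]
\end{corollary}

\begin{proof}
Let $D_1$ be a round ball with perimeter less than $\varepsilon/2$. Let $D_0$ be a smooth closed ball in its interior with perimeter greater than $\varepsilon+1/\varepsilon$. By \cite{P} this pair arises from a diffeomorphism $G$. Apply Theorem \ref{precise} with parameter $\varepsilon/2$. The sequence $(f_j^1)$ bounds $L(f)$, and part (3) bounds the integral.
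\end{proof}

\end{document}
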